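\documentclass[11pt]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Proposition}{Proposition}[section]
\newtheorem{Corollary}{Corollary}[section]
\theoremstyle{remark}
\newtheorem{Remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}\newcommand{\Z}{\mathbb Z}
\newcommand{\cA}{\mathcal A}\newcommand{\cC}{\mathcal C}
\newcommand{\cH}{\mathcal H}\newcommand{\cN}{\mathcal N}
\newcommand{\cX}{\mathcal X}\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\Tr}{Tr}\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}\DeclareMathOperator{\diag}{diag}

\begin{document}
\title[Spectral dichotomy for long-range and strip operators]{Global theory and spectral dichotomy for one-frequency long-range and strip operators}
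\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend Avila's global theory to analytic one-frequency operators with matrix coefficients and hopping of infinite range. For every Diophantine frequency we prove that a typical such operator has no singular continuous spectrum: for almost every phase it is the direct sum of an Anderson localized part and a purely absolutely continuous part, carried by disjoint relatively open subsets of the spectrum. The same holds for Schr\"odinger operators on a strip of any width with a typical Hermitian potential. No coupling is assumed large or small. The proof rests on a two-variable form of the multiplicative Jensen formula of Ge, Jitomirskaya, You and Zhou, valid even when neither the operator nor its Aubry dual has a transfer matrix.
\end{abstract}
\maketitle

\section{Introduction}
\subsection{Jensen's formula in two noncommuting variables}
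If $f$ is analytic in an annulus, Jensen's formula shows that the mean of $\ln|f|$ over $|w|=e^t$ is piecewise affine in $t$, with integer slopes and with corners at the zeros. For two variables this fails: the mean over a torus is in general strictly convex on an open set \cite{PR}. We will see that the one-variable picture returns when the two variables commute only up to an irrational phase.

Fix an irrational $\alpha$, an integer $r\ge1$ and $\varrho>0$. Let $X,Y$ be unitaries with $YX=e^{2\pi i\alpha}XY$, and put $Z^\mu=X^kY^n$ for $\mu=(k,n)\in\Z^2$. Let $\cA$ be the Banach $*$-algebra of series
$$
a=\sum_\mu a_\mu Z^\mu,\qquad a_\mu\in M_r(\C),\qquad \sum_{k,n}\|a_{k,n}\|e^{\varrho(|k|+|n|)}<\infty .
$$
It carries the trace $\Tr a=\tr a_0$ and acts on $\ell^2(\Z,\C^r)$ by
\begin{equation}\label{op}
(\pi_x(a)u)_j=\sum_{k,n}a_{k,n}e^{2\pi ik(x+j\alpha)}u_{j+n},\qquad x\in\T=\R/\Z .
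\end{equation}
For $p=(t,\tau)\in Q=(-\varrho,\varrho)^2$ set
$$
a_p=\sum_\mu a_\mu e^{\mu\cdot p}Z^\mu,\qquad R(a,p)=\Tr\ln|a_p|\in[-\infty,\infty).
$$
Here $t$ complexifies the phase of the operator, and $\tau$ the phase of its Aubry dual. We call $p$ \emph{regular} for $a$ if $a_p$ is invertible as an operator.

\begin{Theorem}\label{jensen}
Let $\alpha$ be irrational and $a\in\cA$. Either $R(a,\cdot)\equiv-\infty$, or the following hold.
\begin{enumerate}
\item On each compact subset of $Q$, $R(a,\cdot)$ is the maximum of finitely many affine functions with gradients in $\Z^2$.
\item A point is regular if and only if $R(a,\cdot)$ is affine near it.
\item $R(a',\cdot)\to R(a,\cdot)$ locally uniformly as $a'\to a$.
\end{enumerate}
\end{Theorem}

\begin{Remark}
For the strip operator $h=Y+Y^{-1}+V(X)$ we have
\begin{equation}\label{strip}
R(h-E,(t,\tau))=\sum_{j=1}^{2r}\max\{L_j(E,t),\tau\}-r\tau,
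\end{equation}
where $L_1\ge\dots\ge L_{2r}$ are the Lyapunov exponents of the transfer matrices on the circle $|e^{2\pi ix}|=e^t$ (see Section \ref{rest}). So the corners in $\tau$ are Lyapunov exponents. For $r=1$, the multiplicative Jensen formula of \cite{GJYZ} says that the corners in $t$ are dual Lyapunov exponents.
\end{Remark}

\subsection{Global theory for long-range and strip operators}
Let $\cH$ be the real Banach space of self-adjoint elements of $\cA$. Let $\cH_0\subset\cH$ be the affine subspace of strip operators $Y+Y^{-1}+V(X)$ with Hermitian $V$. For $h\in\cH$ write $H_x=\pi_x(h)$. Let $\Sigma$ be the spectrum and $\cN$ the density of states measure, $\int f\,d\cN=\Tr f(h)$.

For scalar Schr\"odinger operators, Avila divided $\Sigma$ into supercritical, critical and subcritical energies \cite{Av15}. He proved the \emph{spectral dichotomy}: a typical operator is the sum of a localized and an absolutely continuous part \cite{Av15,Av23}. We address the same problem in $\cH$ and $\cH_0$.

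Call $E\in\R$ \emph{flat} if $R(h-E,\cdot)\equiv-\infty$, that is, if $\int\ln|E-E'|\,d\cN(E')=-\infty$. Otherwise let $\Delta(E)$ be the subdifferential of the even function $R(h-E,\cdot)$ at $0$. By Theorem \ref{jensen} it is a centrally symmetric lattice polygon, equal to $\{0\}$ exactly when $E\notin\Sigma$. We call a nonflat $E\in\Sigma$
\begin{enumerate}
\item \emph{supercritical} if $\Delta(E)$ is a segment of the $t$-axis;
\item \emph{subcritical} if $\Delta(E)$ is a segment in any other direction;
\item \emph{critical} if $\Delta(E)$ has nonempty interior.
\end{enumerate}
The first two sets are denoted by $\Sigma_{\rm sup}$ and $\Sigma_{\rm sub}$. For scalar Schr\"odinger operators \eqref{strip} reads $R=\max\{L_1(E,t),|\tau|\}$, and these are Avila's regimes.

Recall that $\alpha$ is \emph{Diophantine} if $\|k\alpha\|_{\R/\Z}\ge\kappa|k|^{-\nu}$ for some $\kappa,\nu>0$ and all $k\neq0$. The next result has no exceptional operators or phases.

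\begin{Theorem}\label{ac}
Let $\alpha$ be Diophantine and $h\in\cH$. The sets $\Sigma_{\rm sub}$ and $\Sigma_{\rm sup}$ are relatively open in $\Sigma$. For every $x$, $H_x$ is purely absolutely continuous on $\Sigma_{\rm sub}$. The measure $\cN$ is absolutely continuous on $\Sigma_{\rm sub}\cup\Sigma_{\rm sup}$.
\end{Theorem}

As in \cite{Av15}, typical means prevalent (Section \ref{prev}). Our main result is the following.

\begin{Theorem}[The spectral dichotomy]\label{main}
Let $\alpha$ be Diophantine. For a prevalent set of $h\in\cH$, and also for a prevalent set of $h\in\cH_0$:
\begin{enumerate}
\item there are at most countably many critical energies, and $\cN$ is carried by $\Sigma_{\rm sub}\cup\Sigma_{\rm sup}$;
\item for almost every $x$, $H_x$ has pure point spectrum on $\Sigma_{\rm sup}$, with exponentially decaying eigenfunctions;
\item for almost every $x$, $H_x$ has no singular continuous spectrum.
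\end{enumerate}
\end{Theorem}

\begin{Remark}
For scalar Schr\"odinger operators Avila proved that typically there are no critical energies at all. We prove only countability, which suffices for the spectral conclusions.
\end{Remark}

\begin{Remark}
Part (2) uses only perturbations by scalar potentials, so it holds for typical potentials with any fixed hopping. Part (1) uses complex Hermitian perturbations. We do not claim it within the class of real symmetric potentials with $r\ge2$, where $R$ has the extra symmetry $\tau\mapsto-\tau$.
\end{Remark}

\subsection{Aubry duality and earlier work}
Ge, Jitomirskaya, You and Zhou \cite{GJYZ} extended Aubry duality to complex phases. They observed that the averaged Green's function is invariant under duality without self-adjointness, and that it is a derivative of the Lyapunov exponent. This identified the corners of the complexified exponent with dual exponents, and the acceleration with half the dimension of a center bundle. These ideas are the starting point of the present paper.

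For matrix cocycles, quantization of acceleration and its relation to domination are due to Avila, Jitomirskaya and Sadel \cite{AJS}. Their results essentially contain Theorem \ref{jensen} when a transfer matrix exists. On strips, Kotani and Simon \cite{KS} located the absolutely continuous spectrum. Han and Schlag \cite{HS} extended the localization theorem of Bourgain and Goldstein \cite{BG} to block Jacobi matrices with no zero exponent, for almost every frequency. These results leave open whether singular spectrum typically occurs where an exponent vanishes.

For infinite range, Ge and Jitomirskaya \cite{GJ} constructed the center for duals of scalar Schr\"odinger operators. Li, Wang, You and Zhou \cite{LWYZ} constructed it in weighted sequence spaces for small potentials; see also \cite{LWWZ}. They proved localization and absolute continuity of $\cN$ for analytic hopping and large potentials, and pointed out that a global theory for general hopping was missing. Perturbative results at a fixed Diophantine frequency also include localization \cite{CSZ} and purely absolutely continuous spectrum \cite{El,WXZ}. In physics, a classification by the dominant harmonics of periodic approximants was proposed in \cite{GACR}. To our knowledge, Theorem \ref{main} was not known for long-range operators, or for strips of any width $r\ge2$.

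\smallskip
Section \ref{appl} gives applications and Section \ref{ideas} outlines the method. After the preliminaries in Section \ref{pre}, Section \ref{center} constructs the center and Section \ref{pj} proves Theorem \ref{jensen}. Sections \ref{sub}--\ref{crit} treat the three regimes, and Section \ref{rest} proves the corollaries. One reducibility statement is postponed to Section \ref{kam}.

\section{Other applications}\label{appl}
In this section $\alpha$ is Diophantine.

\subsection{Spectral type on the strip}
For typical strip operators the spectral type is determined by one Lyapunov exponent.

\begin{Corollary}\label{c1}
For a prevalent set of $h\in\cH_0$ and almost every $x$, $H_x$ has Anderson localization on $\{E:L_r(E,0)>0\}$ and is purely absolutely continuous on $\{E:L_r(E,0)=0\}$.
\end{Corollary}

\subsection{Duals of Schr\"odinger operators}
The next statement holds whatever the acceleration.

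\begin{Corollary}\label{c2}
Let $V=\sum V_ke^{2\pi ikx}$ be real analytic, and let $L(E)$ be the Lyapunov exponent of the Schr\"odinger operator with potential $V$. For every $\theta$, the operator
$u\mapsto\big(\sum_kV_ku_{j+k}+2\cos2\pi(\theta+j\alpha)u_j\big)_j$
is purely absolutely continuous on $\{E:L(E)>0\}$.
\end{Corollary}

\subsection{A physics application}
If $X,Y$ are magnetic translations on $\ell^2(\Z^2,\C^r)$, then $h\in\cH$ is a general $r$-band tight-binding Hamiltonian with exponentially decaying hopping and flux $\alpha$. Hofstadter's model $X+X^{-1}+Y+Y^{-1}$ has spectrum of zero measure (see \cite{AK}). This behavior is exceptional.

\begin{Corollary}\label{c3}
For a prevalent set of $h\in\cH$, the two-dimensional magnetic operator has purely absolutely continuous spectrum.
\end{Corollary}

\section{Our approach}\label{ideas}
The function $R$ replaces the Lyapunov exponent. Its derivatives are averaged Green's functions, and duality acts on it by a quarter turn of $Q$. There are four steps.
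\begin{enumerate}
\item \emph{Quantization.} At a regular point $\partial_\tau R$ is an index, and by duality so is $\partial_tR$. Regular points are dense, because a bounded solution would violate a convexity inequality for finite-volume determinants.
\item \emph{The center.} The jump of the Green's function across a corner line of $R$ defines a finite-dimensional cocycle. At a subcritical energy it is almost reducible. Hence the Green's function is close to an algebraic function of the energy and has few singularities.
\item \emph{Localization.} At a supercritical energy, the center of the dual operator confines a solution to a bounded number of short intervals. Low Fourier modes of the potential can then separate double resonances.
\item \emph{Critical energies.} There, two affine pieces of $R$ take the same value at $0$. If this persisted under all perturbations, two different Green's functions would coincide.
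\end{enumerate}

\section{Preliminaries}\label{pre}
\subsection{Determinants and Green's functions}
The $C^*$-completion of $\cA$ is the algebra of $r\times r$ matrices over the irrational rotation algebra. On it, $\Tr$ and every $\pi_x$ with $x\in\T$ are faithful, and $\Tr b=\int_\T\tr\pi_x(b)(0,0)\,dx$. In particular, $b$ is invertible whenever $b^*b$ is. The function $b\mapsto\Tr\ln|b|$ is plurisubharmonic \cite{Br}. On invertible elements it is pluriharmonic, with differential $\Re\Tr(b^{-1}db)$ \cite{FK}.

The element $a_p$ is holomorphic in complex $p$, and $\Im p$ acts by trace-preserving automorphisms. So $R(a,\cdot)$ is finite and convex, or identically $-\infty$. The regular set is open. Near a regular $p$ we have $a_q^{-1}=(G^p)_q$ for a single series $G^p=\sum G^p_\mu Z^\mu$. By Cauchy's estimate $\|G^p_\mu\|e^{\mu\cdot p}$ decays exponentially. With $\partial_ia=\sum\mu_ia_\mu Z^\mu$,
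\begin{equation}\label{grad}
\nabla R(a,p)=\Re\big(\Tr(G^p\partial_1a),\ \Tr(G^p\partial_2a)\big).
\end{equation}

The \emph{line $t$} is the set of $x\in\C/\Z$ with $|e^{2\pi ix}|=e^t$. Let $\ell_\tau=\{u:(e^{-\tau j}u_j)\in\ell^2\}$. For $x$ on the line $t$, the operator $\pi_x(a)$ on $\ell_\tau$ is unitarily equivalent to $\pi_{\Re x}(a_{(t,\tau)})$ on $\ell^2$. The shift $(Su)_j=u_{j+1}$ satisfies $S\pi_x(a)=\pi_{x+\alpha}(a)S$.

\subsection{Aubry duality}
The substitution $X\mapsto Y$, $Y\mapsto X^{-1}$ defines a trace-preserving $*$-automorphism $a\mapsto\hat a$ of $\cA$, and
\begin{equation}\label{dual}
R(\hat a,(-\tau,t))=R(a,(t,\tau)).
\end{equation}
For real $x$ and polynomially bounded $u$, define distributions on $\T$ by
\begin{equation}\label{U}
U_j(\theta)=\sum_lu_le^{2\pi ij(x+l\alpha)}e^{2\pi il\theta},\qquad j\in\Z.
\end{equation}
Checking on $X$ and $Y$ shows that $u\mapsto U$ intertwines $\pi_x(a)$ with $\pi_\theta(\hat a)$. Also $SU(\theta)=e^{2\pi ix}U(\theta+\alpha)$.

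\subsection{Cocycles close to constants}
For a cocycle $C$ over $\theta\mapsto\theta+\alpha$, we write $C_n$, $n\in\Z$, for its iterates, and $C^B=B(\cdot+\alpha)^{-1}CB$ for its conjugates. Let $\T_\rho$ be the union of the lines $|t|\le\rho$. For matrix functions put $\|F\|_\rho=\sum_{i,j,k}|\hat F_{ij}(k)|e^{\rho|k|}$.

\begin{Lemma}\label{rough}
Let $A$ range over a compact subset of $GL_m(\C)$, and let $\e=\|F\|_0$ be small.
\begin{enumerate}
\item The ordered Lyapunov exponents of $A+F$ and of $A$ differ by $O(\e^{1/m})$.
\item Suppose the spectrum of $A$ has distance at least $\eta$ from the unit circle, and $\e\eta^{-m}$ is small. Then $A+F$ is uniformly hyperbolic, and its stable projection differs from that of $A$ by $O(\e\eta^{-2m})$.
\end{enumerate}
\end{Lemma}
\begin{proof}
Consider the weighted shift on $\ell^2(\Z,\C^m)$ defined by the cocycle along an orbit. A circle centered at $0$ in its resolvent set gives an exponential dichotomy, and the Riesz projection is multiplication by the dichotomy projection \cite{CL}. For $F=0$, on such a circle at distance $\eta$ from the spectrum of $A$, the resolvent is $O(\eta^{-m})$ by the Fourier transform. The Neumann series gives (2). It also shows that every such circle with $\eta\gg\e^{1/m}$ splits the exponents of $A+F$ as it splits those of $A$, which gives (1).
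\end{proof}

\subsection{Prevalence}\label{prev}
A Borel subset of a separable Banach space is \emph{shy} if some compactly supported probability measure vanishes on all of its translates. Subsets of such sets are also called shy, and complements of shy sets are \emph{prevalent}. Countable unions of shy sets are shy \cite{HSY}.

The zero set of a real analytic $f\not\equiv0$ on a ball is shy. Indeed, near any point some derivative $\partial_w^kf$ does not vanish, so there the zero set meets each line parallel to $w$ in a finite set.

\section{Green's functions and the center}\label{center}
Let $(t,\tau_1)$ and $(t,\tau_2)$ be regular for $a$, with $\tau_1<\tau_2$. For $x$ on the line $t$, let $T=\pi_x(a)$, and let $G_i$ be its inverse on $\ell_{\tau_i}$. Let $\cX=\ell_{\tau_1}+\ell_{\tau_2}$, normed by the $\ell^2$ norm of $u_j/\max\{e^{\tau_1j},e^{\tau_2j}\}$. The \emph{center} is
$$\cC_{\tau_1,\tau_2}(x)=\{u\in\cX:Tu=0\}.$$
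Such weighted solution spaces were introduced in \cite{LWYZ}. The shift maps the center at $x$ onto the center at $x+\alpha$, and
\begin{equation}\label{growth}
\|S^n\|_{\cX\to\cX}\le\max\{e^{\tau_1n},e^{\tau_2n}\},\qquad n\in\Z.
\end{equation}
Let $\chi$ be multiplication by the indicator of $\{j\ge0\}$.

\begin{Lemma}\label{index}
\begin{enumerate}
\item At a regular point, both traces in \eqref{grad} are integers.
\item $\Pi=(G_2-G_1)[T,\chi]$ is a projection of $\cX$ onto the center, and
$$\dim\cC_{\tau_1,\tau_2}(x)=\partial_\tau R(a,(t,\tau_2))-\partial_\tau R(a,(t,\tau_1)).$$
\item If $(t,\tau)$ is regular and $\tau_1<\tau<\tau_2$, then $\cC_{\tau_1,\tau_2}=\cC_{\tau_1,\tau}\oplus\cC_{\tau,\tau_2}$.
\end{enumerate}
\end{Lemma}
\begin{proof}
The commutator $[S^n,\chi]$ involves only the $|n|$ pairs of sites at distance $|n|$ on opposite sides of the cut. As a map $\cX\to\ell_{\tau_1}\cap\ell_{\tau_2}$ it has norm $O(e^{|n|\max|\tau_i|})$. Hence $[T,\chi]$ is trace class between these spaces.

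On $\ell_{\tau_i}$ we have $G_i[T,\chi]=\chi-G_i\chi T$. A trace class difference of two idempotents has integer trace \cite{Ka}. This trace is continuous in $x$, so it equals its average over the line. Each pair of sites contributes equally to the average, so the terms of $a$ containing $Y^n$ are counted with weight $n$. Thus
$$\tr(G_i[T,\chi])=\Tr(G^{(t,\tau_i)}\partial_2a)\in\Z.$$
The same argument for $\hat a$ treats $\partial_1$. This proves (1).

The operator $G_2\chi+G_1(1-\chi)$ is a right inverse of $T$ on $\cX$. Therefore $1-(G_2\chi+G_1(1-\chi))T$ is a projection onto $\ker T$. It equals $\Pi$, because $\chi=G_2T\chi$ and $1-\chi=G_1T(1-\chi)$. Its rank is its trace, which gives (2). In (3), a vector in both summands lies in $\ell_\tau$ and so vanishes. The dimensions add up by (2).
\end{proof}

This gives the analogue of the formula of \cite{GJYZ}.

\begin{Corollary}\label{exponents}
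Suppose that only finitely many points of $\{t\}\times[\tau_1,\tau_2]$ are not regular. Then the Lyapunov exponents of $S$ on $\cC_{\tau_1,\tau_2}$ are the corners of $R(a,(t,\cdot))$ in $(\tau_1,\tau_2)$, and their multiplicities are the jumps of the slope. On the subbundle belonging to a corner $\gamma$ we have $\|S^n\|=O_\e(e^{\gamma n+\e|n|})$ for every $\e>0$, uniformly in $x$.
\end{Corollary}
\begin{proof}
By Lemma \ref{index}, the center is the direct sum of the continuous bundles $\cC_{\gamma-\e,\gamma+\e}$, which do not depend on small $\e$. On each of them all the weighted norms are uniformly equivalent, by compactness. Apply \eqref{growth}.
\end{proof}

\section{The two-variable formula: Proof of Theorem \ref{jensen}}\label{pj}
Assume that $R=R(a,\cdot)$ is finite. As in \cite{AJS}, we look for a line on which a finite-scale estimate holds at every phase.

\begin{Proposition}\label{dense}
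Regular points are dense in $Q$.
\end{Proposition}
\begin{proof}
For $\omega:\Z\to\R$ with Lipschitz constant less than $\varrho$, put $T^\omega=e^{-\omega}\pi_x(a)e^\omega$. For a finite interval $I$ let
$$\Lambda(I,x,\omega)=\tfrac12\ln\det\big(1_I(T^\omega)^*T^\omega1_I\big).$$
This is the logarithm of the volume spanned by the $r|I|$ columns of $T^\omega$ indexed by $I$. It is subharmonic in $x$ and subadditive in $I$. By the Cauchy--Binet formula it is convex in $\omega$.

\emph{Step 1: a good line.} For the linear weight $\omega(j)=\tau j$ and $x$ on the line $t$,
\begin{equation}\label{szego}
\int\Lambda(I,x,\tau j)\,dx\ge|I|R(t,\tau),\qquad \sup_x\Lambda(I,x,\tau j)\le|I|R(t,\tau)+o(|I|).
\end{equation}
Indeed, let $M=(T^\omega)^*T^\omega$. Concavity gives $\tr\ln(1_IM1_I)\ge\tr(1_I\ln M)$, and hence the first bound. By polynomial approximation and unique ergodicity, $|I|^{-1}\tr\ln(\e+1_IM1_I)$ tends to $\Tr\ln(\e+a_p^*a_p)$ uniformly in $x$. Letting $\e\to0$ gives the second bound. That bound is unaffected if $T^\omega1_I$ is changed by an operator of bounded trace norm.

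Fix $\tau$. By \eqref{szego}, the subharmonic functions $(2n+1)^{-1}\Lambda([-n,n],x,\tau j)$ converge to $R$ in $L^1_{\rm loc}$ of the annulus. Their gradients then converge in $L^1_{\rm loc}$ as well \cite[Theorem 3.2.13]{Ho}. By Fubini's theorem, a subsequence converges in $W^{1,1}$, hence uniformly, on almost every line $t$. A convex function is differentiable almost everywhere. So there is a dense set of points $p$ at which $R$ is differentiable and this uniform convergence holds. We show that each such $p$ is regular. Replacing $a$ by $a_p$ and decreasing $\varrho$, assume $p=0$.

\emph{Step 2: a bounded solution.} Suppose that $a$ is not invertible. For each $\e>0$ there is a unit vector $u\in\ell^2$ with $\|\pi_0(a)u\|\le\e$. Put $w_i(j)=e^{-\e|j-i|}$. Then
$$\sum_i\|w_iu\|_\infty^2\ge1,\qquad\sum_i\|w_i\pi_0(a)u\|_\infty^2=O(\e).$$
Commuting $w_i$ with $\pi_0(a)$ costs $O(\e)\|w_iu\|_\infty$. So for some $i$, the vector $v=w_iu$ satisfies $\|\pi_0(a)v\|_\infty=O(\sqrt\e)\|v\|_\infty$. Normalize $v$, shift its maximum to $0$, and let $\e\to0$ along a subsequence. We obtain a real $x$ and a sequence $u$ with
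$$\pi_x(a)u=0,\qquad|u_0|=\|u\|_\infty=1.$$

\emph{Step 3: convexity in the weight.} Let $\omega(j)=\delta|j|$ and
$$s=R(0,\delta)+R(0,-\delta)-2R(0).$$
Differentiability gives $s=o(\delta)$, so we may fix a small $\delta>2s$. The weights $\pm\omega$ are linear on each half-line. On the columns indexed by a half-line, replacing them by the linear weight changes $T^{\pm\omega}$ by a trace class operator. Hence \eqref{szego} gives
\begin{equation}\label{halves}
\Lambda([-n,-1],x,\pm\omega)+\Lambda([1,n],x,\pm\omega)\le n(2R(0)+s)+o(n).
\end{equation}
Let $I=[-n,n]$, with $n$ in the subsequence of Step 1. Convexity and subadditivity give
$$\Lambda(I,x,\omega)\ge2\Lambda(I,x,0)-\Lambda(I,x,-\omega)\ge n(2R(0)-s)-o(n).$$
On the other hand, $\|T^\omega(e^{-\omega}u1_I)\|=O(e^{-\delta n})$. Since $|u_0|=1$, one of the columns at the site $0$ lies within $O(e^{-\delta n})$ of the span of the other columns indexed by $I$. By \eqref{halves},
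$$\Lambda(I,x,\omega)\le n(2R(0)+s-\delta)+o(n).$$
The two bounds contradict $\delta>2s$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{jensen}]
On the regular set, $\nabla R$ is continuous and integer valued, so $R$ is locally affine there. A compact set allows only finitely many integer gradients, and a convex function has at most one supporting affine function with a given gradient. With Proposition \ref{dense}, this proves (1).

Let $O$ be an open square on which $R$ is affine. Take two regular points of $O$ on one vertical line. Their center is zero by Lemma \ref{index}. The columns of $G_2-G_1$ belong to the center, so the two series $G^p$ coincide. This series then converges absolutely on the segment between the points, and the whole segment is regular. By duality the same holds for horizontal segments. The regular set is open and dense, so any $p\in O$ has regular vertical segments on its left and right that cross the horizontal line through $p$. Hence $p$ is regular, which proves (2).

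Finally, $R(a',p)\to R(a,p)$ at every regular $p$. For convex functions, convergence on a dense set gives (3).
\end{proof}

\section{The subcritical regime: Proof of Theorem \ref{ac}}\label{sub}
\subsection{The center cocycle}\label{cocycle}
Let $\Delta(E_0)=[-b,b]$ with $b=(b_1,b_2)\in\Z^2$ and $b_2>0$. Choose small $\rho,\delta>0$ with $|b_1|\rho<b_2\delta$, so that
$$R(h-E_0,p)=R(h-E_0,0)+|b\cdot p|$$
near the rectangle $|t|\le\rho$, $|\tau|\le\delta$. Its top and bottom sides are regular for $h-z$ when $z$ lies in a small disc $\Omega$ around $E_0$.

By Theorem \ref{jensen}(3), the gradients of $R(h-z,\cdot)$ on the rectangle are close to $[-b,b]$ when $\Omega$ is small. They are integer vectors, so they lie on this segment. Thus on the rectangle $R(h-z,p)$ depends only on $b\cdot p$. In particular $\Sigma_{\rm sub}$ is relatively open. By \eqref{dual}, so is $\Sigma_{\rm sup}$.

The center $\cC_{-\delta,\delta}$ of $h-z$ has dimension $m=2b_2$. Its projection $\Pi(z,x)$ is holomorphic near $\Omega\times\T_\rho$. Holomorphic vector bundles over an annulus are trivial \cite[Theorem 30.4]{Fo}. Take a frame at $z=E_0$, apply $\Pi(z,x)$ to it, and shrink $\Omega$. We obtain bounded holomorphic maps $\Phi:\C^m\to\cX$ and $\Psi=\Phi^{-1}\Pi:\cX\to\C^m$, and a holomorphic cocycle $C$ defined by
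$$S\Phi(z,x)=\Phi(z,x+\alpha)C(z,x).$$
Let $\gamma_j(z)$ be its exponents for real $x$. Corollary \ref{exponents} gives
\begin{equation}\label{thouless}
\int\ln|z-E|\,d\cN(E)=R(h-z,(0,\delta))-b_2\delta+\sum_{j=1}^m\max\{\gamma_j(z),0\}.
\end{equation}
The first term on the right is harmonic in $\Omega$. Since $h$ is self-adjoint, $h_p-z$ is invertible for $|p|<c|\Im z|$. Hence
\begin{equation}\label{gap}
|\gamma_j(z)|\ge c|\Im z|.
\end{equation}

At $z=E_0$, the only corner over the line $t$ is $-b_1t/b_2$. If $b_1\ne0$, replace $C$ by $e^{2\pi ib_1\theta}C(z,b_2\theta)$, with the Diophantine frequency $\alpha/b_2$. For real phases this changes neither the exponents nor the stable projection. By Corollary \ref{exponents} we now have, in both cases,
\begin{equation}\label{subexp}
\|C_n(E_0,\theta)\|=O_\e(e^{\e|n|}),\qquad n\in\Z,\quad\e>0,
\end{equation}
uniformly on the boundary of an annulus.

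\begin{Proposition}\label{qar}
Let the frequency be Diophantine. Let $C(z,\theta)\in GL_m(\C)$ be holomorphic near $\{E_0\}\times\T_\rho$ and satisfy \eqref{subexp} on $\partial\T_\rho$. There are an open interval $J\ni E_0$ and constants $\rho'\in(0,\rho)$, $D>0$ such that the following hold for large $n$, uniformly in $E\in J$.
\begin{enumerate}
\item There are $\ell\in[n,n^2]$, a constant $A$ and a conjugacy $B$ with
$$\|B^{\pm1}\|_{\rho'}\le e^{o(\ell)},\qquad\|C(E,\cdot)^B-A\|_{\rho'}\le e^{-\ell}.$$
\item On the disc $|z-E|<n^{-D}$ there are a matrix polynomial $A(z)$ of degree at most $n$ and a conjugacy $B$, holomorphic in $z$, with
$$\|B^{\pm1}\|_0\le n^D,\qquad\|C(z,\cdot)^B-A(z)\|_0\le2e^{-\sqrt n}.$$
\end{enumerate}
All the matrices $A$ lie in a fixed compact subset of $GL_m(\C)$.
\end{Proposition}

The proof is given in Section \ref{kam}.

\subsection{Absolute continuity}
Below, $J$ may shrink and $D$ may grow from line to line. For $\Im z>0$ and real $x$, let $G=(H_x-z)^{-1}$, and let $G_\pm$ be the inverses on $\ell_{\pm\delta}$. The stable and unstable bundles of $C$ correspond to $\cC_{-\delta,0}$ and $\cC_{0,\delta}$. Let $P(z,x)$ be the stable projection. The identity $G_+-G_-=(G-G_-)+(G_+-G)$ is the decomposition along these bundles. Hence
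\begin{equation}\label{PG}
P=\Psi(G-G_-)[H_x,\chi]\Phi,\qquad Gv=G_-v+\Phi P\Psi(G_+-G_-)v
\end{equation}
for finitely supported $v$.

Put $\eta_n=e^{-n^{1/3}}$, and let $z$ lie in a disc of Proposition \ref{qar}(2), with $\Im z\ge\eta_n$. By \eqref{gap} and Lemma \ref{rough}(1), the eigenvalues of $A(z)$ have distance at least $c\Im z$ from the unit circle. If $P_A(z)$ is the stable projection of $A(z)$, Lemma \ref{rough}(2) gives
\begin{equation}\label{approx}
\sup_x\|P-BP_AB^{-1}\|\le e^{-\sqrt n/2}.
\end{equation}

\emph{Step 1: the spectral measures are H\"older continuous.} Let $E\in J$, $z=E+i\eta$ and $n=\lceil|\ln\eta|^3\rceil$. The cocycles at $E$ and at $z$ are both conjugate to $A(E)+O(n^D\eta)$. So their exponents differ by at most $\eta^{1/m}|\ln\eta|^D$. Between $E$ and $z$, the left side of \eqref{thouless} increases by at least $\frac{\ln2}2\cN([E-\eta,E+\eta])$. Therefore
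$$\cN([E-\eta,E+\eta])\le\eta^{1/m}|\ln\eta|^D.$$
By the spectral theorem and the Cauchy--Schwarz inequality, every entry of $G$ then satisfies
$$\int_\T|G(i,j)|\,dx\le\int\frac{d\cN(E')}{|E'-z|}\le\eta^{1/m-1}|\ln\eta|^D.$$
The first formula in \eqref{PG} bounds $\|P\|$ by a multiple of $1+\sum_{i,j}e^{-\delta(|i|+|j|)}|G(i,j)|$. So the same estimate holds for $\int\|P\|\,dx$. Since $P_A$ does not depend on $x$, \eqref{approx} extends it to $\sup_x\|P\|$. By the second formula in \eqref{PG} it holds for $\sup_x\|G(0,0)\|$. Hence, for every $x$, the spectral measures at the site $0$ vanish on subsets of $J$ of Hausdorff dimension zero.

\emph{Step 2: the singular set has dimension zero.} Cover $J$ by polynomially many discs of Proposition \ref{qar}(2), in such a way that the concentric discs of half the radius still cover $J$. For each disc, take the discriminant of the squarefree part of $\det(\lambda-A(z))$. It is a nonzero polynomial in $z$ of degree $O(n)$. Let $\mathcal Z_n$ be the set of all zeros of these discriminants, so that $\#\mathcal Z_n\le n^D$. Put $s_n=e^{-n^{1/4}}$. The set
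$$\mathcal Z=\{E\in J:\dist(E,\mathcal Z_n)<s_n\text{ for infinitely many }n\}$$
has Hausdorff dimension zero.

Let $E\in J\setminus\mathcal Z$ and let $n$ be large. On the disc $|z-E|<s_n$, the distinct eigenvalues of $A(z)$ are holomorphic and never meet. Each is either stable or unstable throughout the part $\Im z\ge\eta_n$. Take a stable $\lambda$ and an unstable $\lambda'$. The function $\ln|\lambda-\lambda'|$ is harmonic and bounded above, and it is at least $\ln(cs_n)$ at $E+is_n/2$. By Harnack's inequality, $|\lambda-\lambda'|\ge s_n^D$ for $|z-E|\le s_n/2$. So $P_A$ extends holomorphically to this smaller disc, with $\|P_A\|\le s_n^{-D}$. Cauchy's estimate and \eqref{approx} give
$$\|P(E+i\eta,x)-P(E+i\eta_n,x)\|\le s_n^{-D}\eta_{n-1}+2e^{-\sqrt n/2},\qquad\eta_n\le\eta\le\eta_{n-1}.$$
The right side is summable. So $P$, and with it $G(0,0)$, stays bounded as $\eta\to0$.

Thus the singular parts of the spectral measures at $0$, restricted to $J$, are carried by $\mathcal Z$. They vanish by Step 1. Replacing $x$ by $x+j\alpha$ treats the site $j$. This proves that $H_x$ is purely absolutely continuous on $\Sigma_{\rm sub}$, and averaging in $x$ gives the same for $\cN$. Finally, $h$ and $\hat h$ have the same $\cN$, and supercritical energies of $h$ are subcritical for $\hat h$. \qed

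\section{The supercritical regime}\label{sup}
Write $H_I=1_IH_x1_I$. We call $(h,x)$ \emph{resonant at scale $k$} if there are disjoint intervals $I',I''\subset[-k^2,k^2]$, unit vectors $u',u''$ supported on them, a real $E$ and an integer $1\le j\le k$ such that
\begin{gather}
\|(H_{I'}-E)u'\|,\ \|(H_{I''}-E)u''\|\le e^{-(2\varrho+2)k},\label{r1}\\
\Big|\sum_l(|u_l'|^2-|u_l''|^2)e^{2\pi ijl\alpha}\Big|\ge e^{-k}.\label{r2}
\end{gather}
We remove resonances by varying the potential, an idea used for smooth potentials by Chulaevsky \cite{Chu}.

\begin{Lemma}\label{wegner}
For a prevalent set of $h$ in $\cH$, and in $\cH_0$, almost every $x$ has only finitely many resonant scales.
\end{Lemma}
\begin{proof}
Let $M(s)=M_0+sW$ be Hermitian matrices of size $d$. Consider the real $s$ for which some unit vector $\xi$ has $\|M(s)\xi\|\le\e$ and $|\langle\xi,W\xi\rangle|\ge\eta$. For two such parameters,
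$$|s-s'|\,|\langle\xi,W\xi'\rangle|\le2\e.$$
If $d+1$ of them were pairwise more than $2d\e/\eta$ apart, the matrix $(\langle\xi_i,W\xi_j\rangle)$ would be strictly diagonally dominant. This is impossible, since its rank is at most $d$. So these parameters have measure at most $4d^2\e/\eta$.

Fix $h$ and $x$, and add to $h$ the scalar potential
$$\sum_{j\ge1}e^{-2\varrho j}\big(s_j\cos(2\pi j\,\cdot)+s_j'\sin(2\pi j\,\cdot)\big),$$
with $s_j,s_j'$ independent and uniform on $[-1,1]$. For given $I',I'',j$, apply the estimate to $M=H_{I'}\otimes1-1\otimes H_{I''}$ and $\xi=u'\otimes u''$. By \eqref{r1} we may take $\e=2e^{-(2\varrho+2)k}$. By \eqref{r2} we may take $\eta=\frac12e^{-(2\varrho+1)k}$ for one of the parameters $s_j,s_j'$. Summing over $I',I'',j$, the probability of resonance at scale $k$ is at most $k^{O(1)}e^{-k}$. Resonance is a closed condition on $(h,x)$, so the Borel--Cantelli lemma and Fubini's theorem finish the proof.
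\end{proof}

\begin{Proposition}\label{loc}
Let $\alpha$ be Diophantine, and suppose $(h,x)$ has finitely many resonant scales. If $E\in\Sigma_{\rm sup}$, $H_xu=Eu$ and $|u_l|\le1+|l|$, then $u$ decays exponentially.
\end{Proposition}
\begin{proof}
Assume $u\ne0$. Section \ref{cocycle} applies to $\hat h$ at $E$, with $b_1=0$, and gives $\Phi,\Psi,C$. Let $M$ be a large integer and $N=4M$. Apply Proposition \ref{qar}(1) with $n=\lceil N^{1/5}\rceil$. Write $C^B=A+F$, and write $\rho$ for $\rho'$. Note that $\ln N=o(\ell)$ and $\ell=O(N^{2/5})$.

\emph{Step 1: almost localization} (compare \cite{AJ}). Define $U$ by \eqref{U}. It is an $\cX$-valued distribution whose $l$-th Fourier coefficient has norm a fixed multiple of $|u_l|$. It is annihilated by $\pi_\theta(\hat h)-E$. So $U=\Pi U=\Phi By$, where $y=B^{-1}\Psi U$. The relation $SU(\theta)=e^{2\pi ix}U(\theta+\alpha)$ becomes
\begin{equation}\label{y}
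(e^{2\pi i(x+l\alpha)}-A)\hat y(l)=\sum_{l'}\hat F(l-l')\hat y(l').
\end{equation}
Let $\Xi$ consist of all sites $|l|>N$, together with the sites $|l|\le N$ for which $e^{2\pi i(x+l\alpha)}$ is within $N^{-\nu-1}$ of an eigenvalue of $A$. By the Diophantine condition there are at most $m$ sites of the second kind. For $l\notin\Xi$, \eqref{y} gives
$$|\hat y(l)|\le\tfrac12\sup_{l'}e^{-\rho|l-l'|}|\hat y(l')|.$$
Iterating, we get $|\hat y(l)|\le\sup_{s\in\Xi}e^{-\rho|l-s|}|\hat y(s)|$ for all $l$. The bounds on $B^{\pm1}$ now yield
\begin{equation}\label{al}
|u_l|\le e^{o(\ell)}\sup_{s\in\Xi}\ \sup_{l'}e^{-\rho(|l-s|+|s-l'|)}|u_{l'}|.
\end{equation}
In particular, $|u_l|\le e^{o(\ell)-\rho\dist(l,\Xi)/2}$ for $|l|\le N$.

\emph{Step 2: two approximate eigenvectors.} Put $d=M/(4m)$, and suppose that $|u_M|\ge e^{-\rho d/10}$. The site $-M$ is treated in the same way. Choose sites
$$c_1\in[-2M,-M),\qquad c_2\in[M/10,M),\qquad c_3\in[M,2M),$$
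each at distance at least $d$ from $\Xi$. Let $I'=(c_1,c_2]$ and $I''=(c_2,c_3]$. For large $M$ and $I\in\{I',I''\}$ we have $\|u1_I\|\ge e^{-\rho d/10}$. Within distance $d/2$ of each $c_i$ we have $|u_l|\le e^{o(\ell)-\rho d/4}$. Hence
$$\|(H_I-E)u1_I\|\le e^{-\rho d/5}.$$
So the normalized restrictions $u',u''$ satisfy \eqref{r1} with $k=\lceil\sqrt N\rceil$.

If $l\in I$ and $l'\notin I$, some $c_i$ lies between them, so $|l-s|+|s-l'|\ge d$ for all $s\in\Xi$. Thus \eqref{al} gives
$$|u_l|\le e^{o(\ell)-\rho\dist(l,\Xi)}\|u1_I\|+e^{-\rho d/3},\qquad l\in I.$$
Let $f_l=|u_l'|^2-|u_l''|^2$, and let $\mathcal T$ be the set of sites in $[-2M,2M]$ within distance $\ell$ of $\Xi$. It is a union of at most $m$ intervals, $\#\mathcal T\le3m\ell$, and
$$\sum f_l=0,\qquad\sum|f_l|=2,\qquad\sum_{l\notin\mathcal T}|f_l|\le e^{-\rho\ell}.$$

\emph{Step 3: a low Fourier mode separates them.} Choose $l_0\in\mathcal T$ with $|f_{l_0}|\ge1/(3m\ell)$, and set
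$$w(\zeta)=\prod_{l\in\mathcal T\setminus\{l_0\}}(\zeta-e^{2\pi il\alpha}).$$
The function $\ln\max\{|1-e^{2\pi i\theta}|,N^{-\nu-1}\}$ has variation $O(\ln N)$ and mean $o(1)$. Diophantine rotations have polynomially small discrepancy. By Koksma's inequality \cite{KN}, sums of this function over $O(\ell)$ consecutive points of an orbit are $o(\ell)$, uniformly. Therefore
$$\sup_{|\zeta|=1}|w(\zeta)|\le e^{o(\ell)},\qquad|w(e^{2\pi il_0\alpha})|\ge e^{-o(\ell)}.$$
For the second bound we used that the truncation does not affect differences of sites in $\mathcal T$. It follows that $|\sum_lf_lw(e^{2\pi il\alpha})|\ge e^{-o(\ell)}$. Expanding $w$ and using $\sum f_l=0$, we obtain \eqref{r2} for some $1\le j\le3m\ell\le k$.

So $(h,x)$ is resonant at scale $k$. This happens for only finitely many $M$, and hence $|u_l|\le e^{-\rho|l|/(40m)}$ for large $|l|$.
\end{proof}

\section{Critical and flat energies: Proof of Theorem \ref{main}}\label{crit}
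Let $\mathcal K$ be $\cH$ or $\cH_0$. In this section $\alpha$ may be any irrational number until the final proof.

\begin{Lemma}\label{flat}
For a prevalent set of $h\in\mathcal K$, $\cN$ has no atoms and gives no mass to the flat energies.
\end{Lemma}
\begin{proof}
Put $h_s=h+s(X+X^{-1})$. The function
$$\mathcal E(s)=(\Tr\otimes\Tr)\ln|h_s\otimes1-1\otimes h_s|$$
is subharmonic in $s\in\C$ \cite{Br}. For real $s$ it equals $\iint\ln|E-E'|\,d\cN_s\,d\cN_s$.

The elements $(X+X^{-1})_{(t,0)}$ with $t=\varrho/3$ and $t=\varrho/2$ are normal, and their spectra are disjoint ellipses. So for large real $s$ and every $E$, one of these two points is regular for $h_s-E$. By Theorem \ref{jensen}(3), the logarithmic potential of $\cN_s$ is then finite and continuous, so $\mathcal E(s)>-\infty$. Hence $\mathcal E(s)>-\infty$ outside a polar set, and in particular for almost every real $s$. For such $s$ the potential is finite $\cN_s$-almost everywhere.
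\end{proof}

Let $\mathcal B\subset\mathcal K$ be a ball on which two points $p,q$ are regular. The gradients $b=\nabla R(h,p)$ and $b'=\nabla R(h,q)$ are constant on $\mathcal B$. The real analytic function
\begin{equation}\label{f}
f(h)=\big(R(h,p)-b\cdot p\big)-\big(R(h,q)-b'\cdot q\big)
\end{equation}
compares the values at $0$ of the two affine pieces.

\begin{Proposition}\label{nonzero}
If $b\ne\pm b'$, then $f\not\equiv0$.
\end{Proposition}
\begin{proof}
Suppose $f\equiv0$. For an expression in $G$, let $\sum^\pm$ denote the sum of its values at $G^p$ and $G^{-p}$ minus its values at $G^q$ and $G^{-q}$. Define continuous linear and bilinear forms on $\cA$ by
$$\mathcal L(w)={\sum}^\pm\Tr(Gw),\qquad\mathcal Q(w,w')={\sum}^\pm\Tr(GwGw').$$
Since $(G^p)^*=G^{-p}$, the first two derivatives of $f$ are $\frac12\mathcal L$ and $-\frac12\mathcal Q$. So both forms vanish on the complex span of the directions of $\mathcal K$. If $\mathcal K=\cH$, this span is $\cA$.

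\emph{The forms also vanish on $\cA$ when $\mathcal K=\cH_0$.} Choose $h=Y+Y^{-1}+V\in\mathcal B$ such that only scalars commute with all the Fourier coefficients $V_k$. Let $\mathcal W$ be the closed span of $h\cA$, $\cA h$, $\partial_2h$ and all matrix potentials $g(X)$. The form $\mathcal L$ vanishes on $h\cA+\cA h$ because $\sum^\pm1=0$. It vanishes on $\partial_2h$ by Lemma \ref{index}(1), since $R$ is even. So $\mathcal L$ vanishes on $\mathcal W$.

We claim that $\mathcal W=\cA$. Modulo potentials,
$$hg-g(\cdot-\alpha)h\equiv\big(g(\cdot+\alpha)-g(\cdot-\alpha)\big)Y,\qquad hgY-g(\cdot+\alpha)Yh\equiv\big(Vg-(gV)(\cdot+\alpha)\big)Y.$$
The first identity gives $gY\in\mathcal W$ for every $g$ of mean zero. The second then gives $[V_k,M]Y\in\mathcal W$ for all matrices $M$, and these commutators span the traceless matrices. Also $h+\partial_2h\equiv2Y$. So $\mathcal W$ contains every $gY$. Considering the elements $gY^nh$ and using induction in both directions, it contains every $gY^n$. This proves the claim.

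Thus $\mathcal L=0$, that is, $\sum^\pm G=0$ as a formal series. We have $GhwG=wG$, $GwhG=Gw$ and $G(\partial_2h)G=-\partial_2G$. Therefore $\mathcal Q(w,\cdot)=0$ for $w\in h\cA+\cA h+\C\partial_2h$. The symmetric form $\mathcal Q$ also vanishes on pairs of potentials, so $\mathcal Q=0$.

\emph{Conclusion.} Take $w=MZ^\xi$ and $w'=M'(Z^\xi)^{-1}(Z^\lambda)^{-1}$, with matrices $M,M'$ and $\xi,\lambda\in\Z^2$. Then
$$0=\mathcal Q(w,w')=\sum_\mu c_{\lambda,\mu}\,e^{2\pi i\alpha(\xi_2\mu_1-\xi_1\mu_2)}\,{\sum}^\pm\tr(G_{\lambda-\mu}MG_\mu M'),\qquad|c_{\lambda,\mu}|=1,$$
and the series converges absolutely. Since $\alpha$ is irrational, distinct $\mu$ give distinct characters of $\xi$. So every coefficient vanishes. Taking matrix units for $M,M'$, we find that every finite linear combination $\phi$ of entries of the $G_\mu$ satisfies
$${\sum}^\pm\phi(G)={\sum}^\pm\phi(G)^2=0.$$
Hence $\phi(G^p)$ equals $\phi(G^q)$ or $\phi(G^{-q})$. A complex vector space is not the union of two proper subspaces, so $G^p=G^q$ or $G^p=G^{-q}$. By \eqref{grad}, $b=\pm b'$, a contradiction.
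\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Consider all functions \eqref{f} with $b\neq\pm b'$, rational $p,q$, and $\mathcal B$ in a countable base of balls. If $E$ is critical, then $\Delta(E)$ has two vertices $b\ne\pm b'$, and the corresponding affine pieces agree at $0$. So $f(h-E)=0$ for one of these countably many $f$.

If $h$ has uncountably many critical energies, then one of the analytic functions $E\mapsto f(h-E)$ vanishes on its whole interval of definition. In particular it vanishes at a rational $E$. By Proposition \ref{nonzero} and Section \ref{prev}, such $h$ form a shy set. Together with Lemma \ref{flat}, this proves (1).

For spectrally almost every $E$ there is a nonzero solution with $|u_l|\le1+|l|$ (Shnol's theorem; see \cite{Han} for long range). So Lemma \ref{wegner} and Proposition \ref{loc} give (2).

The average over $x$ of the trace of the spectral measure at any site is $\cN$. By (1), for almost every $x$ all spectral measures are carried by $\Sigma_{\rm sub}\cup\Sigma_{\rm sup}$. Now (3) follows from (2) and Theorem \ref{ac}.
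\end{proof}

\section{Proofs of the remaining results}\label{rest}
\begin{proof}[Proof of \eqref{strip}]
Since $h$ has finite range in $Y$, Sections \ref{center} and \ref{pj} apply with $\tau$ ranging over $\R$. For large $|\tau|$, the Neumann series shows that $(t,\tau)$ is regular and $R=r|\tau|$. The center of a large window then has dimension $2r$, so it is the whole solution space. By Theorem \ref{jensen}, Corollary \ref{exponents} applies for all but countably many $t$, and it gives \eqref{strip}. Both sides are continuous in $t$.
\end{proof}

\begin{proof}[Proof of Corollaries \ref{c1}--\ref{c3}]
For real $E$ and $t=0$, the exponents come in opposite pairs. By \eqref{strip}, $\Delta(E)$ lies in the $t$-axis exactly when $L_r(E,0)>0$. So Corollary \ref{c1} follows from Theorems \ref{ac} and \ref{main}.

For $r=1$, the spectral energies with $L(E)>0$ are supercritical for $h$, and so subcritical for $\hat h$. The operator in Corollary \ref{c2} is $\pi_\theta(\hat h)$, so Theorem \ref{ac} applies.

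The spectral measures of the magnetic operator are absolutely continuous with respect to $\cN$. Hence Corollary \ref{c3} follows from Theorem \ref{ac} and Theorem \ref{main}(1).
\end{proof}

\section{Proof of Proposition \ref{qar}}\label{kam}
We first bring the cocycle close to a constant. The use of factorization on the boundary is taken from Avila's proof of the almost reducibility conjecture \cite{Av23}.

\begin{Lemma}\label{arc}
Suppose that $C$ is holomorphic near $\T_\rho$ and satisfies \eqref{subexp} on $\partial\T_\rho$. Then a sequence of holomorphic conjugates of $C$ converges to a unitary constant, locally uniformly inside $\T_\rho$.
\end{Lemma}
\begin{proof}
Lift $\T_\rho$ to a strip, and put $g=\sum_{n\in\Z}e^{-2\e|n|}C_n^*C_n$ on its boundary. Then $g$ and $g^{-1}$ are bounded, and
$$e^{-2\e}g\le C^*g(\cdot+\alpha)C\le e^{2\e}g.$$
The strip is conformally a disc. By the Wiener--Masani theorem \cite{WM}, $g=W^*W$ almost everywhere on the boundary, with $W^{\pm1}$ bounded and holomorphic inside. The factor $W$ is unique up to a constant unitary on the left. So $W(\theta+1)=U_\e W(\theta)$ with $U_\e$ unitary.

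By the maximum principle, $A_\e=W(\cdot+\alpha)CW^{-1}$ satisfies $\|A_\e^{\pm1}\|\le e^\e$ in the strip. Along a sequence $\e\to0$ we have $U_\e\to U$, and $A_\e\to A$ locally uniformly. The limit $A$ is holomorphic with unitary values, hence constant. It commutes with $U$, since $A_\e(\theta+1)=U_\e A_\e(\theta)U_\e^{-1}$.

Using a branch of the logarithm near the spectrum of $U$, write $U_\e=e^{2\pi i\Theta_\e}$. Then $\Theta_\e\to\Theta$, and $\Theta$ is Hermitian and commutes with $A$. The map $B=W^{-1}e^{2\pi i\Theta_\e\theta}$ is $1$-periodic, and $C^B\to e^{-2\pi i\alpha\Theta}A$.
\end{proof}

The next lemma is a KAM step in the style of \cite{El,HY,Cha}. Put $\sigma=1/(2m^2+2)$ and $D_0=m(4\nu+2)$.

\begin{Lemma}\label{step}
Let $n$ be a large real number, $0<\rho\le1$ and $\|F\|_\rho\le n^{-D_0}$. Let $A$ have operator norm at most $3$ and eigenvalues of modulus in $[\frac12,2]$. Then there are $K\in[n^{1+2\sigma},n^2]$ and $B$ with $(A+F)^B=A_++F_+$ and
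$$\|F_+\|_{\rho(1-n^{-\sigma})}\le e^{-\rho Kn^{-\sigma}/2},\qquad\|B^{\pm1}\|_s\le n^{D_0}e^{smKn^{-2\sigma}}\quad(0\le s\le\rho).$$
The constant $A_+$ is within $O(n^{-2})$ of a diagonal matrix whose entries have the same moduli as the eigenvalues of $A$. The threshold for $n$ does not depend on $\rho$. For fixed $A$, $B$ and $A_+$ depend holomorphically on $F$.
\end{Lemma}
\begin{proof}
Let $\e=n^{-4\nu-2}$. Triangularize $A$ by a unitary matrix, and conjugate by $\diag(1,\e,\dots,\e^{m-1})$. The cocycle becomes $\Lambda+F$ with $\Lambda=\diag(\lambda_i)$ and a new $F$ of norm $O(\e)$.

Call $(i,j,k)$ resonant if $|k|\le n^2$ and $|\lambda_i-e^{2\pi ik\alpha}\lambda_j|<\e^{1/2}$. By the Diophantine condition, each pair $(i,j)$ has at most one resonant $k=k_{ij}$, and the $k_{ij}$ sum to zero along every cycle of indices. Among the $m^2+1$ numbers $n^{1+2\sigma s}$, $1\le s\le m^2+1$, choose $K$ so that no $|k_{ij}|$ lies in $(Kn^{-2\sigma},K]$.

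We seek $W$ supported on the nonresonant $(i,j,k)$ with $|k|\le K$, and $F'$ supported on all other triples, such that $(\Lambda+F)^{1+W}=\Lambda+F'$. This equation reads
$$\Lambda W-W(\cdot+\alpha)\Lambda-F'=-F-FW+W(\cdot+\alpha)F'.$$
The left side is an invertible linear function of $(W,F')$. If its value has norm $O(\e)$, then $\|W\|_\rho=O(\e^{1/2})$ and $\|F'\|_\rho=O(\e)$. As a function of that value, the right side has Lipschitz constant $O(\e^{1/2})$. The contraction principle gives a solution, holomorphic in $F$.

Now $F'$ consists of resonant monomials with $|k_{ij}|\le Kn^{-2\sigma}$ and of modes $|k|>K$. By the cycle condition, those $k_{ij}$ equal $k_i-k_j$ for integers $|k_i|\le mKn^{-2\sigma}$. Conjugation by $\diag(e^{2\pi ik_i\theta})$ makes the resonant monomials constant, and we include them in $A_+$. On the smaller annulus, the remaining terms have norm $O(\e e^{-\rho Kn^{-\sigma}+2\rho mKn^{-2\sigma}})$. This gives the bound on $F_+$. The bounds on $B^{\pm1}$ follow by multiplying the conjugacies.
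\end{proof}

\begin{proof}[Proof of Proposition \ref{qar}]
Decrease $\rho$ so that $\rho\le1$, and fix a large $n_*$. By Lemma \ref{arc}, after one fixed conjugacy, $C(E,\cdot)$ is within $n_*^{-4D_0}$ of a unitary constant in $\|\cdot\|_{\rho/2}$ for all $E$ in an interval $J\ni E_0$.

Given $n$, let $n_j=n^{4^{-j}}$, and let $i$ be such that $n_*\le n_i<n_*^4$. Apply Lemma \ref{step} successively with $n_i,n_{i-1},\dots,n_1$. For large $n_*$, the width stays above $\rho'=\rho/4$ and each error is small enough for the next step. The eigenvalue moduli stay in $[\frac12,2]$ by Gershgorin's theorem. The product $B'$ of these conjugacies satisfies
\begin{equation}\label{Bprime}
\|B'^{\pm1}\|_s=O\big(n^{D_0}e^{O(s\sqrt n)}\big),\qquad0\le s\le\rho',
\end{equation}
and $C(E,\cdot)^{B'}$ is within $\frac12n^{-D_0}$ of a constant.

For (1), apply Lemma \ref{step} once more, with $n$, and put $\ell=\rho'Kn^{-\sigma}/2$. Then $n\le\ell\le n^2$. The logarithms of the norms of the total conjugacy and of its inverse are $O(\sqrt n+Kn^{-2\sigma})=o(\ell)$.

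For (2), use the width $s=n^{-1/2}$, on which \eqref{Bprime} is $O(n^{D_0})$. For $|z-E|\le n^{-3D_0-1}$, the cocycle $C(z,\cdot)^{B'}$ is within $n^{-D_0}$ of the same constant in $\|\cdot\|_s$. Lemma \ref{step} gives holomorphic $B(z,\cdot)$ and $A_+(z)$, with polynomial bounds on $\|B^{\pm1}\|_0$ and error at most $e^{-\sqrt n}$. On the disc of half the radius, replacing $A_+(z)$ by its Taylor polynomial of degree $n$ costs $O(2^{-n})$.
\end{proof}

\end{document}
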